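\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\pa{\partial}
\def\e{\varepsilon}
\def\les{\lesssim}
\def\n{\mathfrak n}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cI{\mathcal I}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2.\ }

\title[Smooth type II blow up speeds]{Classification of smooth one-bubble blow up speeds for the four dimensional energy critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the blow up speeds of all $\mathcal C^\infty$ radial solutions of the focusing cubic wave equation on $\RR^{1+4}$ which concentrate one ground state in finite time. The concentration scale satisfies either
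$$\lambda(t)\sim \frac{e^{-5/3}}{\sqrt2}(T-t)e^{-\sqrt{|\log(T-t)|}},\quad\mbox{or}\quad \lambda(t)\sim \frac{c\,(T-t)^\ell}{|\log (T-t)|^{\frac{\ell}{\ell-1}}}\ \mbox{ for an integer }\ell\ge2,$$
or it vanishes faster than every power of $T-t$. The solutions of Hillairet and Rapha\"el belong to the first case. We construct smooth solutions for every $\ell\geq2$, and for every prescribed smooth monotone scale which vanishes to infinite order.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem}

The subject of this paper is the focusing wave equation
\begin{equation}\label{wave}
\pa_{tt}u-\Delta u=u^3,\qquad (t,x)\in\RR\times\RR^4 .
\end{equation}
Its energy $E(u,\pa_tu)=\int\frac12(\pa_tu)^2+\frac12|\nabla u|^2-\frac14u^4$ is conserved and scale invariant. The ground state is
$$Q(r)=\frac1{1+r^2/8},$$
and Kenig and Merle \cite{KM} described the dynamics below its energy. Above that level a solution may blow up at a finite time $T$ while remaining bounded in $\dot H^1\times L^2$. This is type II blow up. By Duyckaerts, Kenig, Martel and Merle \cite{DKMM}, following C\^ote, Kenig, Lawrie and Schlag \cite{CKLS}, a radial type II solution splits into a convergent part and finitely many rescaled copies of $\pm Q$.

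We call a radial finite energy solution a \emph{one-bubble solution} if, for some continuous $\lambda>0$ and some $(u^*,v^*)$,
\begin{equation}\label{one}
\Big(u(t)-\frac1{\lambda(t)}Q\Big(\frac{\cdot}{\lambda(t)}\Big),\pa_tu(t)\Big)\to(u^*,v^*)\ \mbox{ in }\dot H^1\times L^2,\qquad \frac{\lambda(t)}{T-t}\to0\quad\mbox{as }t\to T .
\end{equation}
Up to sign, this covers every radial type II solution with $\liminf_{t\to T}\|\nabla u(t)\|_{L^2}^2<2\|\nabla Q\|^2_{L^2}$. We ask which functions $\lambda$ can occur when the initial data are smooth.

\subsection{On the known blow up speeds}

Krieger, Schlag and Tataru \cite{KST} found a continuum of polynomial speeds in dimension three, for solutions of limited regularity. Samuelian \cite{Sa} did the same in dimensions four and five; see also Jendrej \cite{J5}. Smooth one-bubble solutions of \eqref{wave} were obtained by Hillairet and Rapha\"el \cite{HR}, with energy arbitrarily close to $E(Q,0)$ and
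\begin{equation}\label{HR}
\lambda(t)=(T-t)e^{-\sqrt{|\log(T-t)|}(1+o(1))}.
\end{equation}
They left two problems open: to show that \eqref{HR} is the slowest concentration available to smooth solutions near $Q$, and to construct smooth solutions with other speeds. Jendrej \cite{Jb} proved $\lambda\les (T-t)^2$ under a regularity assumption on $(u^*,v^*)$, rather than on the data.

More is known for corotational wave maps. The speed \eqref{HR} first appeared there, in the work of Rapha\"el and Rodnianski \cite{RR}, and K.~Kim \cite{KK} computed the universal constant in front of it for those solutions. Jeong \cite{Je} constructed smooth solutions with the speeds \eqref{r2} below. Jendrej, Lawrie and Rodriguez \cite{JLR} related the speed to the behaviour of the radiation at the origin.

Smooth solutions with quantized speeds have recently been constructed for Schr\"odinger maps \cite{JXYZ} and for the three dimensional critical Schr\"odinger \cite{TK} and wave \cite{Ka} equations. Kadar \cite{Ka} also shows that quantization fails for non radial solutions with several bubbles, and treats an exponential speed. These results describe particular families of solutions. A classification into quantized and faster regimes was proved by Jeong, Kim, Kim and Kwon \cite{JKKK} for the integrable Calogero--Moser derivative Schr\"odinger equation. We know of no such classification for an energy critical wave equation.

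\subsection{Statement of the results}

By propagation of regularity, $\mathcal C^\infty$ data give a solution in $\mathcal C^\infty([0,T)\times\RR^4)$. We call such a solution smooth.

\begin{theorem}[Classification of the blow up speeds]\label{th1}
Let $u$ be a smooth one-bubble solution of \eqref{wave}. Then exactly one of the following holds as $t\to T$.

\noindent{\rm (i)} Universal speed:
\begin{equation}\label{r1}
\lambda(t)=\Big(\frac{e^{-5/3}}{\sqrt2}+o(1)\Big)(T-t)\,e^{-\sqrt{|\log(T-t)|}}.
\end{equation}
{\rm (ii)} Excited speeds: for some integer $\ell\ge2$ and some $c>0$,
\begin{equation}\label{r2}
\lambda(t)=(c+o(1))\frac{(T-t)^\ell}{|\log(T-t)|^{\frac\ell{\ell-1}}}.
\end{equation}
{\rm (iii)} Flat speeds: $\lambda(t)=O((T-t)^k)$ for every $k$.
\end{theorem}

\begin{theorem}[Existence of the excited and flat speeds]\label{th2}
Let $\alpha^*>0$. In each of the following cases there are radial $\mathcal C^\infty_c$ data with $E(u_0,u_1)<E(Q,0)+\alpha^*$ which generate a one-bubble solution with the indicated speed.

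\noindent{\rm (a)} The speed \eqref{r2}, for any integer $\ell\ge2$ and any $c>0$.

\noindent{\rm (b)} The speed $\lambda(t)=\lambda_0(T-t)$, for any nondecreasing $\lambda_0\in\mathcal C^\infty([0,1])$ which is positive on $(0,1]$ and vanishes to infinite order at $0$.
\end{theorem}

\noindent{\it Comments on the results}

{\it 1. On the solutions of Hillairet and Rapha\"el}: A solution satisfying \eqref{HR} can only be in case (i). So that case occurs, and for the solutions of \cite{HR} the $o(1)$ in the exponent is replaced by an explicit prefactor. Theorem \ref{th1} also shows that \eqref{r1} is the slowest smooth speed. This settles the first problem of \cite{HR} for radial solutions, with no smallness assumption on $(u^*,v^*)$. Theorem \ref{th2} settles the second. Our proofs use neither the estimates of \cite{HR} on the flow nor any numerical verification.

{\it 2. On quantization}: Smoothness quantizes the speed at every finite order, but not beyond. By Theorem \ref{th2}(b), smooth solutions can concentrate arbitrarily fast, for instance with $\lambda=\exp(-\exp\frac1{T-t})$.

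{\it 3. Limitations}: We do not treat non radial solutions or several bubbles. We make no claim about the codimension of the set of data leading to a given speed.

\subsection{Strategy of the proof}

\step1{A nonlocal law for the scale} We work in the energy norm on the backward light cone and use no corrected profile. As in \cite{Jb,JLR}, we test the equation against the resonance. A Morawetz estimate at a moving scale, together with a one dimensional observability estimate, shows that the quadratic error is smaller than the main terms by a power. (Local decay also replaces repulsivity in the construction of \cite{TK}, at a higher level of regularity.) Smoothness is used only once, through transport along incoming light rays. The result is the integro-differential law \eqref{law}. It is a wave analogue of the nonlocal law used by D\'avila, del Pino and Wei \cite{DPW} for the harmonic map flow.

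\step2{Quantization} The rescaled limits of $\lambda|\log\lambda|$ solve an obstacle problem with polynomial forcing. The scale could a priori be extremely small on whole intervals. We exclude this by a nondegeneracy argument of the kind familiar for obstacle problems \cite{Caf}. The limits are then polynomials, one monomial dominates, and \eqref{law} yields the logarithmic corrections.

\step3{Construction} We prescribe $u(t,0)=1/\lambda(t)$ and solve the equation as an evolution in $r$. The negative eigenvalue plays no role in this direction. The solution is matched to infinite order with an outer solution which is smooth across the cone. Iterated inner and outer corrections go back to \cite{KST}, and we work in symbol classes as in \cite{Ka}.

\subsection{Notations}

From now on we replace $u(t)$ by $u(T-t)/\sqrt8$. The singularity is then at $t=0$, and the equation is
$$\Box u=8u^3,\qquad \Box=\pa_t^2-\Delta .$$
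With $\mu=\sqrt8\lambda$, the bubble, its derivatives and the linearized operator are
$$W=\frac{\mu}{\mu^2+r^2},\quad Y=\pa_\mu W=\frac{r^2-\mu^2}{(r^2+\mu^2)^2},\quad Z=\pa_\mu Y=O\Big(\frac\mu{(r+\mu)^4}\Big),\quad H=-\Delta-24W^2 .$$
Thus $HY=0$. In the variable $y=r/\mu$ the same letters refer to $\mu=1$. Spatial integrals, $L^2$ norms and the product $(f,g)$ use the measure $r^3dr$ unless another measure is written. Direct computation gives
\begin{equation}\label{int}
\begin{gathered}
\int_{r\le R}Y^2=\log\frac R\mu-\frac76+O\Big(\frac{\mu^2}{R^2}\Big),\qquad (Y,Y-r^{-2})=-\frac16,\qquad (Y,Z)=-\frac1{2\mu},\\
(8W^3,1)=2\mu,\qquad (8W^3,\log r)=\mu(2\log\mu+1).
\end{gathered}
\end{equation}
We set $\|f\|_\rho^2=\int_{r\le\rho}|f_r|^2+|f|^2/r^2$, so that $|rf|\les\|f\|_\rho$ for $r\le\rho$. The smooth cut off $0\le\chi\le1$ equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$, and $\chi_\rho=\chi(\cdot/\rho)$.

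Fix $\Phi\in\mathcal C_c^\infty(0<y<1)$ with $(\Phi,Y)=1$. The operator $H$ has one negative eigenvalue $-e_0^2$, with an exponentially decaying eigenfunction $\cY$. For radial $f\in\dot H^1$ one has the standard bound (see \cite{DM})
\begin{equation}\label{coer}
(Hf,f)\ge c\|\nabla f\|_{L^2}^2-c^{-1}\big[(f,\cY)^2+(f,\Phi)^2\big].
\end{equation}

We shall use the constant $\kappa=2e^{-1/6}$ and the adjoint operators
$$\cK h(t)=-\int_0^\infty h'(t-s)\log s\,ds,\qquad \cK^*h(t)=\int_0^\infty h'(t+s)\log s\,ds .$$
For $\mathrm{Re}\,z>0$ we have $\cK e^{zt}=(\gamma+\log z)e^{zt}$, where $\gamma$ is Euler's constant. The function $\cK h$ vanishes to the left of the support of $h$, and equals $-\int h(s)(t-s)^{-1}ds$ to the right of it.

The letter $c$ denotes small positive constants, and $a\approx b$ means $a\les b\les a$. The notation $O(b^{a-})$ means $O(b^{a-\delta})$ for every $\delta>0$.

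\section{Description of the trapped regime}

In Sections 2 to 5, $u$ is a fixed smooth one-bubble solution, and constants may depend on $u$.

\subsection{Modulation}

Write $u=W+w$ and
$$G(y)=\mu w(t,\mu y),\qquad \dot G(y)=\mu^2u_t(t,\mu y),\qquad ds=dt/\mu .$$
By \eqref{one} and the implicit function theorem, there is a smooth $\mu$ on some interval $(0,t_0]$ with $\mu/\lambda\to\sqrt8$ and $(G,\Phi)=0$. When $\mu$ is integrated against $\cK h$, we use a fixed smooth extension which vanishes for large $t$. With $\mu'=d\mu/dt$, the equation becomes
\begin{equation}\label{eqG}
G_s=\dot G-\mu'Y+\mu'(1+y\pa_y)G,\qquad \dot G_s=-HG+24WG^2+8G^3+\mu'(2+y\pa_y)\dot G .
\end{equation}
We measure the solution in the cone by
$$\n(t)=\|w(t)\|_t+\|u_t(t)\|_{L^2(r\le t)}+\Theta\Big(\frac{\mu(t)}t\Big),\qquad \Theta(x)=x\log\Big(e+\frac1x\Big).$$
By \eqref{one}, $\n(t)\to0$ as $t\to0$. We take $t_0$ such that $\n$ is small on $(0,t_0]$. Pairing \eqref{eqG} with $\Phi$ gives
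\begin{equation}\label{mod}
\mu'\big[1-((1+y\pa_y)G,\Phi)\big]=(\dot G,\Phi).
\end{equation}
In particular $|\mu'|\les1$.

For $0\le a\le t_0/4$ and $\sigma>0$, let $u^{a,\sigma}(t,r)=\sigma u(a+\sigma t,\sigma r)$. This solution has scale $\mu(a+\sigma t)/\sigma$. We consider it on the cone $r\le t\le t_+:=(t_0-a)/\sigma$, and define its function $\n$ by the same formula.

\begin{definition}
Let $K>0$ and $0<\e\ll1$. We say that $u^{a,\sigma}$ is $(\e,K)$-trapped if $t_+\ge1$ and $\n(t)\le\e t^K$ for $\frac12\le t\le t_+$.
\end{definition}

Until the end of Section 3 we consider a trapped solution, drop the superscripts, and put $L=|\log\e|$. The letter $I$ denotes a compact interval of $(1,\infty)$. Constants may depend on $I$ and $K$, but not on $a,\sigma,\e$.

Since $|\mu'|\les1$ we have $\n\les1$ on $[\frac12,t_+]$. Also $\n(t_+)\gtrsim1$, and the original solution is smooth for $t_0/2\le t\le t_0$. Hence
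\begin{equation}\label{top}
t_+^{-K}\les\e,\qquad |\pa^ju|\les_j t_+^{-1-j}\quad\mbox{for }t_+/2\le t\le t_+,\ r\le t.
\end{equation}
On $I$ we have $\|w\|_1+\|u_t\|_{L^2(r\le1)}+\mu|\log\mu|\les\e$, and therefore $\mu\les\e/L$. The size of the radiation near the bubble is
$$X^2=\mu\int_{r\le1}\frac{w^2}{r(r+\mu)^2}=\int_{y\le1/\mu}\frac{G^2}{y(1+y)^2}\les\e^2 .$$
From \eqref{mod} and its $s$ derivative,
\begin{equation}\label{mu2}
|\mu'|\les\e,\qquad |\mu\mu''|\les X+\e|\mu'|\qquad\mbox{on }I.
\end{equation}

\subsection{The momentum of the bubble}

For a constant $\rho\in[\sup_I\mu,1]$ set
$$\Pi_\rho=(\chi_\rho u_t,Y)-\mu'(\chi_\rho w,Z).$$
Since $w_t=u_t-\mu'Y$, $u_{tt}=-Hw+24Ww^2+8w^3$ and $HY=0$,
$$\Pi_\rho'=(w,[\Delta,\chi_\rho]Y)+(24Ww^2+8w^3,\chi_\rho Y)+\mu'^2(\chi_\rho Y,Z)-\mu''(\chi_\rho w,Z)-\mu'^2(\chi_\rho w,\pa_\mu Z).$$
We have $W+|w|\les1/r$, $|(\chi_\rho w,Z)|\les X$ and $|(\chi_\rho w,\pa_\mu Z)|\les\e/\mu$. With \eqref{int} and \eqref{mu2} this yields
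\begin{align}
\Pi_\rho'&=(w,[\Delta,\chi_\rho]Y)-\Big(\frac12+O\Big(\e+\frac{\mu^2}{\rho^2}\Big)\Big)\frac{\mu'^2}\mu+O\Big(\frac{X^2}\mu\Big),\label{Pa}\\
\Pi_\rho&=(\chi_\rho w,Y)'+\mu'(\chi_\rho Y,Y)+O(\e^2).\label{Pb}
\end{align}

Let $\Pi=\Pi_1$ and $\Xi=[\Delta,\chi]r^{-2}$. The commutator is antisymmetric, so $(r^{-2},\Xi)=0$ and $(W,\Xi)=O(\mu^3)$. Moreover $(\chi w,Y-r^{-2})=O(\mu\e)$. Using \eqref{int} again, we obtain
\begin{align}
\Pi'&=(u,\Xi)-\Big(\frac12+O(\e)\Big)\frac{\mu'^2}\mu+O\Big(\frac{X^2}\mu+\e^2\Big),\label{Pc}\\
\Pi&=\Big[(u,\chi r^{-2})-\frac\mu6+O(\e^2)\Big]'+O(\e^2).\label{Pd}
\end{align}
Here $(u,\Xi)=O(\e)$. Also $(u,\chi r^{-2})=O(\e)$, because $(W,\chi r^{-2})=\mu|\log\mu|+O(\mu)$.

\section{Improved bounds}

In this section we compute in two ways the quantity
$$\cI(h)=\int\big[h''(u,\chi r^{-2})-h\,(u,\Xi)\big]dt,\qquad h\in\mathcal C_c^\infty(I).$$
The errors involve
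$$\cB=\int_I\frac{\mu'^2}\mu dt,\qquad \cX=\int_I\frac{X^2}\mu dt .$$
Except in Lemma \ref{osc}, no lower bound on $\mu$ is assumed.

\subsection{Morawetz estimate}

\begin{lemma}\label{mor}
Let $\rho\in \mathcal C^1(I)$ satisfy $\mu\le\rho\le1$ and $\e|\rho'|\le|\mu'|$. Put $g=\chi w$, $q=\sqrt{r^2+\rho^2}$, and
$$D_\rho=\int\frac{\rho^2g_r^2}{q^3}+\frac{g^2}{r^2q}.$$
Then
\begin{equation}\label{Mor}
\int_ID_\rho\,dt\les\e^2+\int_I\frac{X^2}\rho dt+\Big(\int_I\frac{\mu'^2}\rho dt\Big)^{\frac12}\Big(\int_I\frac{\mu'^2}\rho\log\frac{e\rho}\mu\,dt\Big)^{\frac12}.
\end{equation}
\end{lemma}

\begin{proof}
Let $v=\chi u_t$ and $\mathcal N=24W^2g+24Wg^2+8g^3$. Then
$$g_t=v-\mu'\chi Y,\qquad v_t=\Delta g+\mathcal N+\mathfrak e,$$
where $\mathfrak e$ is supported in $\frac12\le r\le1$ and $\|\mathfrak e\|_{L^2}\les\e$. We also use
$$\bar v=r^{-3}\int_0^rv\,r'^3dr',\qquad E_\rho=\int\frac{\bar v^2}{r^2q}.$$
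Hardy's inequality gives $\|\bar v/r\|_{L^2}\les\e$.

\step1{The radial multiplier} The operator $A=q_r\pa_r+\frac12\Delta q$ is antisymmetric, and $|(v,Ag)|\les\e^2$. We have
$$-\frac d{dt}(v,Ag)=-(\Delta g+\mathcal N+\mathfrak e,Ag)+\mu'(v,A(\chi Y))-\rho'(v,(\pa_\rho A)g).$$
Here $q_{rr}=\rho^2q^{-3}$ and $-\Delta^2q=3q^{-3}+6\rho^2q^{-5}+15\rho^4q^{-7}$. Hardy's inequality on $r\les\rho$ therefore gives
$$-(\Delta g,Ag)=\int q_{rr}g_r^2-\tfrac14(\Delta^2q)g^2\gtrsim D_\rho .$$
An integration by parts gives
$$|(\mathcal N,Ag)|\les\int \frac{W^2g^2+W|g|^3+g^4}q\les \frac{X^2}\rho+\e D_\rho,$$
and $(\mathfrak e,Ag)=O(\e^2)$. Next, $|(\pa_\rho A)g|\les\rho q^{-3}(r|g_r|+|g|)$. So the last term is $O(\e|\rho'|(D_\rho/\rho)^{1/2})$, and hence $O(|\mu'|(D_\rho/\rho)^{1/2})$.

Finally, $AY=q^{-1}(r\pa_r+2)Y-\frac12r^2q^{-3}Y$, and $r\pa_r+2$ annihilates $r^{-2}$. Thus
$$|\pa_rA(\chi Y)|\les\mu^2(r+\mu)^{-5}q^{-1}+q^{-4},\qquad |(v,A(\chi Y))|=|(\bar v,\pa_rA(\chi Y))|\les(E_\rho/\rho)^{1/2}.$$
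Collecting these bounds,
\begin{equation}\label{m1}
\int_ID_\rho\,dt\les\e^2+\int_I\Big(\frac{X^2+\mu'^2}\rho+|\mu'|\Big(\frac{E_\rho}\rho\Big)^{\frac12}\Big)dt .
\end{equation}

\step2{Control of $E_\rho$} We differentiate $(\bar v,g/(rq))=O(\e^2)$, using
$$\bar v_t=g_r+r^{-3}\int_0^r(\mathcal N+\mathfrak e)r'^3dr'.$$
The main term is
$$\Big(\bar v,\frac v{rq}\Big)=-\frac12\int_0^\infty(r^3\bar v)^2\pa_r(r^{-4}q^{-1})\,dr\ge2E_\rho .$$
The term containing $g_r$ is $O(D_\rho)$ after an integration by parts, and the one containing $\mathfrak e$ is $O(\e^2)$.

Since $|\mathcal N|\les|g|/r^2$, the term containing $\mathcal N$ is bounded by $\int_0^1\sigma\int_0^\infty|g(\sigma r)g(r)|\frac rq\,dr\,d\sigma$. The map $g\mapsto g(\sigma\cdot)$ has norm at most $1/\sigma$ on $L^2(\frac rqdr)$, so this term is $O(D_\rho)$.

The term containing $\rho'$ is $O(\e|\rho'|(D_\rho/\rho)^{1/2})$. The term containing $\mu'\chi Y$ is bounded by $|\mu'|E_\rho^{1/2}(\int Y^2/q)^{1/2}$, and $\int Y^2/q\les\rho^{-1}\log(e\rho/\mu)$. Hence
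$$\int_IE_\rho\,dt\les\e^2+\int_I\Big(D_\rho+\frac{\mu'^2}\rho\log\frac{e\rho}\mu\Big)dt .$$
Inserting this into \eqref{m1} proves \eqref{Mor}.
\end{proof}

\subsection{Local decay and the inner law}

\begin{proposition}\label{inner}
We have $\cB+\sup_I|\Pi|\les\e$ and $\cX\les\e^{1+c}$. For $h\in\mathcal C^\infty_c(I)$,
\begin{equation}\label{in}
\cI(h)=\int\Big(\frac{\mu h''}6-\frac{h\mu'^2}{2\mu}\Big)dt+O(\e^{1+c}\|h\|_{\mathcal C^2}).
\end{equation}
For fixed $0<\eta\le\frac14$ and $\e$ small,
\begin{equation}\label{ball}
\int_I\big(\|w\|_\eta^2+\|u_t\|^2_{L^2(r\le\eta)}\big)dt\le C\eta\e^2+C_\eta\e^2L^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
\step1{Bound on $\cX$} Let $R=\e^{-c_1}$ with $c_1$ small, and take $\rho=R\mu$ in Lemma \ref{mor}. We have $\|G\|_R^2\les\rho D_\rho$ and
$$\mathcal D:=\int\rho D_\rho\,ds\les R\e^2+\cX+\cB\log R .$$
Let $R_0=R^{\delta_0}$ be as in Lemma \ref{obs}. Splitting the integral defining $X$ at $y=R_0^{-1}$ and $y=R_0$,
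$$X^2\les R_0^{-1}\rho D_\rho+R_0\|G\|^2_{L^2(y\le R_0)}+\mu\e^2 .$$

Let $\vartheta(s)$ be a cut off supported in the interval corresponding to $I$, equal to $1$ except within distance $1$ of its ends. By \eqref{eqG}, on $y<R$ we have
$$(\pa_s^2+H)(\vartheta G)\in\pa_sf_1+f_2+\RR Y,$$
where
\begin{align*}
f_1&=\vartheta\mu'(1+y\pa_y)G+2\vartheta_sG,\\
f_2&=\vartheta\big[\mu'(2+y\pa_y)\dot G+24WG^2+8G^3\big]-\vartheta_s\mu'(1+y\pa_y)G-\vartheta_{ss}G.
\end{align*}
Since $\int\mu'^2ds=\cB$ and $|WG^2|+|G^3|\les\e|G|/y^2$,
$$\int\big(\|f_1\|_{L^2(y<R)}^2+\|f_2\|^2_{H^{-1}(y<R)}\big)ds\les R^2\e^2(1+\cB+\mathcal D).$$
We take the Fourier transform in $s$, apply Lemma \ref{obs} at each frequency, and use Plancherel's theorem. This gives
$$\cX\les R_0^{-1}\mathcal D+R^C\e^2(1+\cB+\mathcal D).$$
For $c_1$ small we conclude that
\begin{equation}\label{XB}
\cX\les\e^{3/2}+\e^c\cB .
\end{equation}

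\step2{The inner law} By \eqref{Pd}, the mean of $\Pi$ on any fixed interval is $O(\e)$. We may therefore enlarge $I$ so that $\Pi=O(\e)$ at both ends. Integrating \eqref{Pc} gives $\cB\les\e+\cX$. Together with \eqref{XB}, this bounds $\cB$ and $\cX$, and then \eqref{Pc} bounds $\Pi$. Inserting \eqref{Pc} and \eqref{Pd} into $\int(h\Pi)'dt=0$ gives \eqref{in}.

\step3{Small balls} We have
$$\int_I(\mu'^2+X^2)dt\le(\cB+\cX)\sup_I\mu\les\e^2/L,\qquad \int_I\mu'^2|\log\mu|dt\les\e\cB\les\e^2.$$
Since $\|w\|_{2\eta}^2\les\eta D_\eta$, the estimate \eqref{Mor} with $\rho=\eta$ bounds $\int_I\|w\|^2_{2\eta}dt$ as in \eqref{ball}. For the kinetic part we integrate
$$\frac d{dt}(u_t,\chi_{2\eta}w)=(u_t,\chi_{2\eta}u_t)-\mu'(\chi_{2\eta}u_t,Y)+O(\|w\|_{2\eta}^2).$$
Here $|(u_t,\chi_{2\eta}w)|\les\eta\e^2$, $|(\chi_{2\eta}u_t,Y)|\le|\Pi|+C_\eta\e$, and $\int_I|\mu'|dt\les\e L^{-1/2}$.
\end{proof}

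\subsection{Oscillations of the scale}

Let $\phi=\tilde\phi*\tilde\phi$, where $\tilde\phi$ is an even mollifier supported in $[-\frac14,\frac14]$, and let $\phi_\eta=\eta^{-1}\phi(\cdot/\eta)$.

\begin{lemma}\label{osc}
Assume that $\mu\approx b:=\e/L$ on a fixed neighbourhood of $I$. Then
$$\|\mu\|_{H^1(I)}\les b,\qquad \|\mu-\mu*\phi_{L^{-2}}\|_{H^1(I)}\les bL^{-3/4}.$$
In particular $\cB\les\e/L$.
\end{lemma}

\begin{proof}
Let $\delta^2_\rho f=f(\cdot+\rho)-2f+f(\cdot-\rho)$. We use the second difference description of $H^1$:
$$\|f-f*\phi_\eta\|_{H^1}\les[f]_\eta:=\Big(\int_0^\eta\|\delta_\rho^2f\|^2_{L^2}\frac{d\rho}{\rho^3}\Big)^{1/2}\les\|f'\|_{L^2}.$$
Here and below, each norm is taken on a slightly larger interval than the one to its left. For the first inequality, write $(f-f*\phi_\eta)'=\int_0^\eta\theta_\rho*\tilde\theta_\rho*f\,\rho^{-2}d\rho$, where $\theta=2\tilde\phi'$ and $\tilde\theta=(t\tilde\phi)'$. Both kernels have mean zero and $\tilde\theta$ is even, so the square function estimate applies.

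Take $c\leq1$ such that $\cX\les\e^{1+c}$, and let $\rho_*=\e^{-c/4}b$. By \eqref{mu2}, $\|\mu''\|_{L^2}\les\e^{1+c/2}/b$. Hence the range $\rho\le\rho_*$ contributes $O(\e^{1+c/4})$ to $[\mu]_\eta$.

For $\rho\ge\rho_*$ we have $\log(\rho/b)\gtrsim L$, and $(\chi_\rho Y,Y)=\log(\rho/\mu)+c_\chi+O(\e^{c/2})$ for a constant $c_\chi$. So \eqref{Pb} reads
$$\mu'\log\frac\rho b=\Pi_\rho-(\chi_\rho w,Y)'-\mu'\Big(c_\chi+\log\frac b\mu\Big)+O(\e^{1+c/2}).$$
The third term on the right is $O(|\mu'|)$ and does not depend on $\rho$. Let $a_\rho^2=\rho^{-1}\int_0^\rho w^2r^2dr$. Then
$$|(\chi_\rho w,Y)|+\rho^2|(w,[\Delta,\chi_\rho]Y)|\les\rho a_\rho,\qquad\int_0^\eta a_\rho^2\frac{d\rho}\rho\le\|w\|_\eta^2 .$$
By \eqref{Pa}, the second difference of a primitive of $\Pi_\rho$ has $L^2$ norm $\les\rho\|a_\rho\|_{L^2}+\rho^{3/2}(\cB+\cX)$. Therefore
$$[\mu]_\eta\les\frac1L\Big[\Big(\int\|w\|^2_\eta dt\Big)^{1/2}+\cB+\|\mu'\|_{L^2}\Big]+\e^{1+c/4}.$$
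The bracket is $O(\e)$. Taking $\eta$ to be a small constant gives $\|\mu\|_{H^1}\les b$, and so $\cB\les b$. For $\eta=L^{-2}$, \eqref{Mor} now gives $\int\|w\|_\eta^2dt\les b^2L^{1/2}$. Hence $[\mu]_\eta\les bL^{-3/4}$.
\end{proof}

\subsection{Incoming regularity and the outer law}

We use the null coordinates $\alpha=t-r$ and $\beta=t+r$.

\begin{lemma}\label{reg}
For $j\ge0$ and $0<\eta<1$, we have $|\pa_\alpha^ju|\les_{j,\eta}\e t^{K-1-j}$ on $\eta t\le r\le t$, $1\le t\le t_+$.
\end{lemma}

\begin{proof}
For $\beta\ge t_+$ this follows from \eqref{top}. The function $\varphi=r^{3/2}u$ solves
\begin{equation}\label{null}
4\pa_\beta\pa_\alpha\varphi=-\tfrac34r^{-2}\varphi+8r^{-3}\varphi^3 .
\end{equation}
For $1\le\beta\le t_+$ let $M_j(\beta)=\sum_{i\le j}\beta^{i-1/2}\sup|\pa_\alpha^i\varphi|$, with the supremum over $0\le\alpha\le\frac{1-\eta}{1+\eta}\beta$. On this segment $|ru|\les\n(t)$, so $M_0\les\min(1,\e\beta^K)$.

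Apply $\pa_\alpha^{j-1}$ to \eqref{null} and integrate in $\beta$. The tame product estimate gives
$$M_j(\beta)\les M_0(\beta)+(\beta/t_+)^{j-\frac12}+\int_\beta^{t_+}(\beta/\beta')^{j-\frac12}M_{j-1}(\beta')\frac{d\beta'}{\beta'} .$$
By interpolation, $M_{j-1}\le\delta M_j+C_\delta M_0$. For $j>K+1$ we take the supremum of $\beta^{-K}M_j$, absorb the term containing $\delta$, and use \eqref{top}. This gives $M_j\les\e\beta^K$.
\end{proof}

\begin{proposition}\label{outer}
Let $k>K-\frac12$ be an integer. There are $m$ and $c>0$ such that, for $f\in\mathcal C_c^\infty(I)$ and $h=f^{(k)}$,
\begin{equation}\label{out}
\cI(h)=-\int\mu\Big(h''\log\frac\mu2+\cK h''\Big)dt+O(\e^{1+c}\|f\|_{\mathcal C^m}).
\end{equation}
Consequently, by \eqref{in},
\begin{equation}\label{law}
\int\Big(h''\mu\log\frac\mu\kappa+\mu\,\cK h''-\frac{h\mu'^2}{2\mu}\Big)dt=O(\e^{1+c}\|f\|_{\mathcal C^m}).
\end{equation}
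\end{proposition}

\begin{proof}
We normalize $\|f\|_{\mathcal C^m}=1$, with $m$ large.

\step1{The test function} Let
\begin{equation}\label{psi}
\psi_h(t,r)=\frac1{r^2}\int_{s<t-r}\frac{h'(s)(t-s)}{\sqrt{(t-s)^2-r^2}}ds .
\end{equation}
For $h=e^{zt}$ this equals $e^{zt}zK_1(zr)/r$, where $K_1$ is the Bessel function. For $\mathrm{Re}\,x>0$,
$$K_1(x)=\frac1x+\frac x2\Big(\log\frac x2+\gamma-\frac12\Big)+O(|x|^2).$$
By Laplace inversion, $\Box\psi_h=0$ for $r>0$, and locally uniformly in $t$,
\begin{equation}\label{exp}
\psi_h=\frac h{r^2}+\frac12\Big[h''\Big(\log\frac r2-\frac12\Big)+\cK h''\Big]+O(r).
\end{equation}
For our $h$, the function $\psi_h=\pa_t^k\psi_f$ vanishes for $\alpha\le1$.

We need two bounds for large $t$. If $r\le t/2$, then $\psi_f=-\int f(s)((t-s)^2-r^2)^{-3/2}ds$. Hence
\begin{equation}\label{ps1}
\psi_h=O(t^{-3-k}),\qquad \psi_h=\tfrac12\cK h''+O(r^2t^{-5-k}).
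\end{equation}
If $r\ge t/4$, we write $(t-s)^2-r^2=(\alpha-s)(\beta-s)$ and use $\int f'=0$ to get
\begin{equation}\label{ps2}
|\pa_\beta^j\psi_f|\les t^{-3/2-j}(1+\alpha)^{-3/2}.
\end{equation}

The function $\Psi=\psi_h-h\chi r^{-2}$ has only a logarithmic singularity on the axis. So $\Box\Psi=-h''\chi r^{-2}+h\Xi$ in the sense of distributions. With $\xi=\chi(t/t_+)$, it follows that
$$\cI(h)=-\int\big(8\xi u^3+[\Box,\xi]u,\Psi\big)dt .$$

\step2{Bounded times} We have $|u^3-W^3|\les W^2|w|+|w|^3$. The pairing of this with $1+|\log r|$ is $O(\e\mu|\log\mu|+\e^3)=O(\e^2)$. By \eqref{exp} and \eqref{int},
$$(8W^3,\Psi)=\mu\Big(h''\log\frac\mu2+\cK h''\Big)+O(\mu^2).$$

\step3{Large times} We use a smooth partition into dyadic regions $t\approx\sigma$, and split each region with $\chi(2r/t)$. Put $\e_\sigma=\e\sigma^K$, so that $\n\les\min(1,\e_\sigma)$ there.

In $r\le t/2$ we have $\int|u^3-W^3|\les t\,\n^2$. By \eqref{ps1}, this part contributes the main term $\xi\mu\cK h''$, with an error $O(\sigma^{-1-k}\e_\sigma^{1+c})$.

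In $r\ge t/4$, Lemma \ref{reg} and the tame product estimate give $|\pa_\alpha^j(u^3)|\les\e_\sigma^{1+c}\sigma^{-3-j}$. We expand $\psi_h=(\pa_\alpha+\pa_\beta)^k\psi_f$ and integrate every $\pa_\alpha$ by parts. By \eqref{ps2} this part is $O(\sigma^{-k-1/2}\e_\sigma^{1+c})$.

If $K(1+c)<k+\frac12$, the sum over $\sigma$ is $O(\e^{1+c})$. The same argument and \eqref{top} bound the contribution of $[\Box,\xi]u$ by $t_+^{-k-1/2}\les\e^{1+c}$. Finally, removing $\xi$ from the main term costs $O(t_+^{-1-k})$.
\end{proof}

\section{Quantization of the blow up speed}

\subsection{The limiting problem}

A smooth radial free wave with trace $p(t)$ on the axis is given by
\begin{equation}\label{mean}
\frac2\pi\int_{-1}^1p(t+r\sigma)\sqrt{1-\sigma^2}\,d\sigma
\end{equation}
wherever $[t-r,t+r]$ lies in the domain of $p$. In particular it is a polynomial if $p$ is.

\begin{proposition}[Compactness]\label{comp}
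Let $u_n$ be $(\e_n,K)$-trapped, with $\e_n\to0$. After extraction, there are a radial finite energy free wave $U$ on $\{t>1,\ r\le t\}$, a continuous function $\zeta\ge0$ and a polynomial $p$ with the following properties.

\noindent{\rm (i)} Locally uniformly in $t>1$,
$$\frac{\mu_n|\log\mu_n|}{\e_n}\to\zeta,\qquad\Big\|\frac{w_n}{\e_n}-U\Big\|_t+\Big\|\frac{\pa_tu_n}{\e_n}-U_t\Big\|_{L^2(r\le t)}\to0 .$$
{\rm (ii)} For $t-r>1$, $U$ is the polynomial free wave with trace $p$.

\noindent{\rm (iii)} $\zeta''\le2p$ in the sense of distributions, with equality on $\{\zeta>0\}$.
\end{proposition}

\begin{proof}
\step1{Weak limits} The energy bounds and $\mu_n=o(\e_n)$ give a weak limit $U$, and $u_n/\e_n\to U$ locally uniformly in $0<r\le t$. The limit solves $\Box U=0$ for $r>0$. It also does so across the axis, which has zero capacity. By the equation, $(w_n,\pa_tu_n)/\e_n$ converges weakly along every convergent sequence of times. By Lemma \ref{reg} and \eqref{null}, $\pa_\alpha u_n/\e_n\to\pa_\alpha U$ locally uniformly in $0<r\le t$.

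By \eqref{Pd} and the bound on $\Pi$, the functions $(u_n,\chi r^{-2})/\e_n$ are uniformly Lipschitz up to $o(1)$. Since $(w_n,\chi r^{-2})/\e_n\to(U,\chi r^{-2})$, we obtain the limit $\zeta$.

Mollifications of $U$ in time are smooth, so the trace $p=U(\cdot,0)$ is a distribution. Green's formula gives
$$\cI_n(h)/\e_n\to\langle\zeta''-2p,h\rangle .$$
For $h=f^{(k)}$, \eqref{out} and dominated convergence show that this limit equals $\langle\zeta'',h\rangle$. So $p^{(k)}=0$, which proves (ii). By \eqref{in}, $2p-\zeta''$ is the limit of $\mu_n'^2/(2\e_n\mu_n)$. This is nonnegative, and it vanishes on $\{\zeta>0\}$ by Lemma \ref{osc}. This proves (iii).

\step2{The negative direction} Let $\gamma_\pm=(\dot G\pm e_0G,\chi(\mu y)\cY)$. From \eqref{eqG} and $(Y,\cY)=0$,
$$\pa_s\gamma_\pm=\pm e_0\gamma_\pm+O(\e^2).$$
Both quantities are $O(\e)$ during an $s$-time $\gtrsim1/\e$ on each side of $I$. Integrating each equation in its stable direction gives $\gamma_\pm=O(\e^2)$ on $I$.

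\step3{Strong convergence} Let
$$\mathsf E_n(t,\rho)=\int_{r\le\rho}\big(\tfrac12(\pa_tu_n)^2+\tfrac12(\pa_ru_n)^2-2u_n^4\big)-\int\big(\tfrac12W_r^2-2W^4\big).$$
For $\rho$ bounded below, expansion around $W$ gives
\begin{equation}\label{En}
\mathsf E_n(t,\rho)=\frac12\int_{r\le\rho}\big((\pa_tu_n)^2+(\pa_rw_n)^2-24W^2w_n^2\big)+o(\e_n^2).
\end{equation}
Let $t_n\to t_*>1$ and fix $\eta$ small. By \eqref{ball}, there is $t'\in[t_n,t_n+\sqrt\eta]$ such that
$$\mathsf E_n(2t'-\eta,\eta)\le (C\sqrt\eta+o(1))\e_n^2.$$
The energy flux through the incoming cone $r=t$ is nonnegative up to $O(\e_n^4)$. So $\mathsf E_n(t_n,t_n)\le\mathsf E_n(t',t')+o(\e_n^2)$. The flux identity on the outgoing cone $\beta=2t'$ reads
$$\mathsf E_n(t',t')=\mathsf E_n(2t'-\eta,\eta)+\int_\eta^{t'}\big(2(\pa_\alpha u_n)^2-2u_n^4\big)(2t'-r,r)\,r^3dr .$$
After division by $\e_n^2$, the integral is asymptotic to the corresponding flux of $U$. That flux is at most the free energy of $U(t')$ in $r\le t'$. Letting $\eta\to0$,
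$$\limsup\frac{\mathsf E_n(t_n,t_n)}{\e_n^2}\le\frac12\int_{r\le t_*}(U_t^2+U_r^2)(t_*).$$

The pair $(z_n,\dot z_n)=((w_n,\pa_tu_n)/\e_n-(U,U_t))(t_n)$ tends weakly to $0$, and $\int_{r\le t_n}W^2U^2\to0$. So \eqref{En} implies
$$\int_{r\le t_n}\dot z_n^2+(\pa_rz_n)^2-24W^2z_n^2\le o(1).$$
The value of $z_n$ at $r=t_n$ tends to $0$, so we may extend $z_n$ to $\RR^4$ with $o(1)$ additional energy. Its rescaled pairings with $\Phi$ and $\cY$ tend to $0$, by the orthogonality condition and step 2. Now \eqref{coer} proves (i).
\end{proof}

\subsection{Absence of contact}

We return to the original solution. Fix an integer $d\ge3$, let $K=d-\frac12$, and define
$$N(\tau)=\max_{0<\sigma\le t_0}\varpi(\sigma/\tau)\,\n(\sigma),\qquad\varpi(x)=\min(x^{1/2},x^{-K}).$$
Then $N(\tau)\to0$ as $\tau\to0$. For each $\theta>0$ and small $\tau$, the solution $u^{0,\theta\tau}$ is $(C_\theta N(\tau),K)$-trapped.

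Let $\tau_n\to0$. A diagonal extraction gives a limit $(U,p,\zeta)$ of $u^{0,\tau_n}$, normalized by $N(\tau_n)$. The conclusions of Proposition \ref{comp} hold for all $t>0$, the function $U$ is a polynomial, and
\begin{equation}\label{grow}
0\le\zeta(t)\le\max(t^{1/2},t^{K+1}).
\end{equation}

\begin{lemma}\label{contact}
Every such limit satisfies $\zeta''=2p$ on $(0,\infty)$.
\end{lemma}

\begin{proof}
\step1{Reduction} If $p\equiv0$, then $\zeta$ is concave and nonnegative. It is therefore positive or identically zero, and we are done.

Otherwise $p$ has finitely many zeros. Where $p<0$, $\zeta$ is strictly concave and cannot vanish. On an interval where $p>0$, $\zeta$ is convex on each component of $\{\zeta>0\}$, so its zero set is connected. The measure $2p-\zeta''$ has no atom at a zero of $\zeta$, since $\zeta'$ cannot jump down at a minimum. It remains to exclude that $\zeta=0$ and $p>0$ near some point $t_1>0$. Assume that this happens.

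\step2{A stopping scale} Put $a_n=\tau_nt_1$ and, in the original variables,
$$\mathsf e_n(\sigma)=\sup_{|t-a_n|\le\sigma}\big(\|w(t)\|_\sigma+\|u_t(t)\|_{L^2(r\le\sigma)}\big),\qquad \mathsf z_n(\sigma)=\sup_{|t-a_n|\le\sigma}\Theta(\mu(t)/\sigma).$$
Call $\sigma$ good if
$$\mathsf z_n(\sigma)<\tfrac14\mathsf e_n(\sigma)\quad\mbox{and}\quad\mathsf e_n(2\sigma)<3\mathsf e_n(\sigma).$$
Locally uniformly for small $s>0$,
$$\frac{\mathsf e_n(s\tau_n)}{N(\tau_n)}\to\frac{p(t_1)s}{\sqrt2}+O(s^2),\qquad\frac{\mathsf z_n(s\tau_n)}{N(\tau_n)}\to0 .$$
Fix $s_0$ small, and let $\sigma_n$ be the largest $\sigma\le s_0\tau_n$ which is not good. It exists because $\mathsf z_n(\sigma)\to\infty$ as $\sigma\to0$. By the above, $\sigma_n/\tau_n\to0$. Let $\e_n=\mathsf e_n(\sigma_n)$. Then $0<\e_n\les N(\tau_n)$, and
\begin{equation}\label{stop}
\mathsf e_n(\sigma)+\mathsf z_n(\sigma)\les\e_n(\sigma/\sigma_n)^{\log_23}\qquad\mbox{for }\sigma_n\le\sigma\le s_0\tau_n .
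\end{equation}

We claim that $u^{a_n-10\sigma_n,\sigma_n}$ is $(C\e_n,K)$-trapped. For $t\sigma_n\le s_0\tau_n$ this follows from \eqref{stop}. For larger $t$, the radius $t\sigma_n$ is comparable to the original time and smaller than it. The size of the solution is then $\les N(\tau_n)(t\sigma_n/\tau_n)^K$. This suffices, since $N(\tau_n)\les\mathsf e_n(s_0\tau_n)\les\e_n(\tau_n/\sigma_n)^K$.

\step3{Contradiction} Let $(\tilde U,\tilde p,\tilde\zeta)$ be a limit of these solutions, normalized by $\e_n$. If $\tilde p$ had positive degree, then $\|\tilde U(t)\|_{t/2}\gtrsim t^2$ for large $t$, contrary to \eqref{stop}. So $\tilde p$ is constant. Strong convergence gives $\mathsf e_n(s\sigma_n)/\e_n\to|\tilde p|s/\sqrt2$ for $s=1,2$.

Hence $\tilde p=\pm\sqrt2$ and $\mathsf e_n(2\sigma_n)/\e_n\to2$. It is therefore the first condition which fails at $\sigma_n$, while $2\sigma_n$ is good. Thus
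$$\max_{[9,11]}\tilde\zeta=\tfrac14,\qquad\max_{[8,12]}\tilde\zeta\le1 .$$
If $\tilde p=-\sqrt2$, then $\tilde\zeta''\le-2\sqrt2$ and $\tilde\zeta\ge0$ force $\tilde\zeta(10)\ge4\sqrt2$. If $\tilde p=\sqrt2$, start from a point of $[9,11]$ where $\tilde\zeta=\frac14$ and move in a direction in which $\tilde\zeta$ does not decrease. Then $\tilde\zeta$ stays positive, so $\tilde\zeta''=2\sqrt2$, and $\tilde\zeta>\sqrt2$ at distance $1$. Both cases are impossible.
\end{proof}

\subsection{Selection of the integer}

\begin{proposition}\label{rv}
Either $\mu=O(t^k)$ for every $k$, or there is an integer $\ell\ge1$ such that, as $\tau\to0$,
$$\frac{\mu(\tau t)}{\mu(\tau)}\to t^\ell\ \mbox{ locally uniformly in }t>0,\qquad \n(\tau)\approx\Theta\Big(\frac{\mu(\tau)}\tau\Big).$$
\end{proposition}

\begin{proof}
If the first alternative fails, choose $d$ such that $t^{-K}\n(t)$ is unbounded. Let $z(t)=t\Theta(\mu(t)/t)$, and define $\mathbf c(\tau)\in\RR^d$ by
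$$\sum_{i=1}^dc_i(\tau)j^i=\frac{z(j\tau)}\tau,\qquad 1\le j\le d.$$
By Lemma \ref{contact} and \eqref{grow}, every limit $\zeta$ of $z(\tau\cdot)/(\tau N(\tau))$ is a polynomial of degree at most $d$ which vanishes at $0$. It also determines $U$. Hence, uniformly for $\frac12\le s\le2$,
\begin{equation}\label{rec}
c_i(s\tau)=s^{i-1}c_i(\tau)+o(N(\tau)),\qquad \n\les|\mathbf c|+o(N),\qquad|\mathbf c|\les N .
\end{equation}

We claim that $|\mathbf c|\approx N$. Since $\tau^{-K}N(\tau)\to\infty$, a point $\sigma$ realizing the maximum $N(\tau)$ tends to $0$ with $\tau$. The inequality $\varpi(xy)\ge\varpi(x)\varpi(y)$ implies that $N(\tau')=\varpi(\sigma/\tau')\n(\sigma)$ for $\tau'$ between $\sigma$ and $\tau$. In particular $N(\sigma)=\n(\sigma)$, so $|\mathbf c(\sigma)|\gtrsim N(\sigma)$.

Move from $\sigma$ towards $\tau$ by factors of two. Going down, $N$ is multiplied by $2^{-K}$ and $|\mathbf c|$ by at least $2^{1-d}$, up to $o(N)$. Going up, these factors are $2^{-1/2}$ and $1$. In both cases $|\mathbf c|/N$ is multiplied by at least $\sqrt2$, up to an additive $o(1)$. So this ratio stays bounded below, which proves the claim.

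Along $\tau=2^{-j}$, \eqref{rec} is now a diagonal recurrence with distinct positive entries and error $o(|\mathbf c|)$. By Poincar\'e's theorem on such recurrences \cite[Chapter 8]{El}, one component dominates: $c_i=o(c_\ell)$ for $i\ne\ell$. So every limit $\zeta$ is a positive multiple of $t^\ell$. Since $\mu\sim z/|\log(z/t)|$, the proposition follows.
\end{proof}

\section{Sharp description of the singularity formation}

\noindent{\bf Proof of Theorem \ref{th1}.} We assume the second alternative of Proposition \ref{rv}, and set
$$b(\tau)=\frac{\mu(\tau)}\tau,\qquad L(\tau)=\log\frac1{b(\tau)},\qquad A(\tau)=\frac{\mu(\tau)}{\tau^\ell},\qquad x=|\log\tau| .$$
The functions $A$ and $L$ are slowly varying. We freely use Potter's bound: for such a function, $A(\tau')/A(\tau)\les_\delta\max(\tau'/\tau,\tau/\tau')^\delta$.

It follows that $u^{0,\tau}$, whose scale is $\mu_\tau(t)=\mu(\tau t)/\tau$, is $(\e,\ell-\frac78)$-trapped with $\e\approx bL$. In particular $|\log\e|\approx L$. So Lemma \ref{osc} applies to $\mu_\tau$, and so does \eqref{law} with $h=f^{(\ell-1)}$. After changing $\tau$ by a fixed factor, $I$ may be any compact interval of $(0,\infty)$. We normalize $\|f\|_{\mathcal C^m}\les1$ in steps 2 to 4.

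\step1{Approximation by a monomial} We claim that
\begin{equation}\label{mono}
\|\mu_\tau-bt^\ell\|_{H^1(I)}\les bL^{-3/4},\qquad|\mu_\tau-bt^\ell|\les bL^{-3/4}t^{\ell+1/4}\quad\mbox{for }t\ge1.
\end{equation}
In \eqref{law}, write $\log(\mu_\tau/\kappa)=-L+\log(\mu_\tau/(\kappa b))$. We use $\|\mu_\tau\|_{H^1}\les b$, the logarithmic growth of the symbol of $\cK$, and the decay $\cK h''=O(t^{-2-\ell})$. This gives
$$L\Big|\int\mu_\tau f^{(\ell+1)}dt\Big|\les b\|f\|_{H^{\ell+1/8}}+\e^{1+c}\|f\|_{H^{m+1}} .$$
By duality, there is a polynomial $P=\sum_{i\le\ell}p_i(\tau)t^i$ such that on $I$
$$\mu_\tau-P=O_{H^{7/8}}(b/L)+O_{H^{-m}}(\e^{1+c}).$$
In particular $p_i=O(b)$. After convolution with $\phi_{L^{-2}}$, the right hand side is $O_{H^1}(bL^{-3/4})$. With Lemma \ref{osc} we obtain $\|\mu_\tau-P\|_{H^1}\les bL^{-3/4}$.

Comparing the scales $\tau$ and $\tau/2$, we see that $\tau^{1-i}p_i(\tau)$ has dyadic increments $O(\tau^{\ell-i}AL^{-3/4})$. For $i<\ell$ this quantity tends to $0$, so summation gives $p_i=O(bL^{-3/4})$. This proves the first bound in \eqref{mono}. The second follows by summing the dyadic increments of $A$. (For $\tau t\gtrsim1$ it is immediate, since then $t^{1/8}\gtrsim L$.)

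\step2{The leading order law} Now write $\log(\mu_\tau/\kappa)=-\log(t/\mu_\tau)+\log(t/\kappa)$ in \eqref{law}. In all terms but the first, we replace $\mu_\tau$ by $bt^\ell$ using \eqref{mono}. We have
$$(t^\ell\log t)^{(\ell+1)}=\frac{\ell!}t,\qquad\int t^\ell\cK f^{(\ell+1)}dt=0,\qquad\int t^{\ell-2}f^{(\ell-1)}dt=0\ \mbox{ if }\ell\ge2 .$$
Therefore
\begin{equation}\label{lead}
\int\Big(\mu_\tau\log\frac t{\mu_\tau}\Big)^{(\ell+1)}f\,dt=\Big(\ell!-\frac12\mathbf 1_{\ell=1}\Big)b\int\frac ft\,dt+O(bL^{-3/4}).
\end{equation}

\step3{The case $\ell\ge2$} Fix $f_0\in\mathcal C^\infty_c(I)$ with integral $1$, and let
$$a(\tau)=\int(\mu L)^{(\ell)}(\tau t)f_0(t)dt.$$
By \eqref{mono}, $a=\ell!AL(1+O(L^{-3/4}))$. By \eqref{lead} with $f=tf_0$, we have $\tau a'=\ell!A(1+O(L^{-3/4}))$. Hence
$$\frac{d}{dx}\log a=-\frac1L+O(L^{-7/4}),\qquad L=(\ell-1)x-\log A .$$
Since $\log A=o(x)$, a first integration gives $\log A=O(\log x)$. A second gives $a\sim c\,x^{-1/(\ell-1)}$ for some $c>0$. This proves \eqref{r2}.

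\step4{The case $\ell=1$: localization of the law} Here \eqref{lead} and \eqref{mono} give
\begin{equation}\label{l1}
\int\mu_\tau''f\,dt=\frac b{2L}\int\frac ft\,dt+O(bL^{-7/4}).
\end{equation}
The function $\theta=\cK f+f\log t$ vanishes to the left of $I$ and is a symbol of order $-1$. It satisfies $\int\theta\,dt/t=0$, because $\cK^*t^{-1}=-t^{-1}\log t$.

Decompose $\theta$ into dyadic pieces $t\approx\sigma$, and apply \eqref{l1} at the scale $\tau\sigma$ to each piece. When $\tau\sigma\gtrsim1$ the bounds needed below hold trivially. By \eqref{mono}, $b/L$ changes by $O(bL^{-7/4}\sigma^{1/2})$ between $\tau$ and $\tau\sigma$. Summing, we get $\int\mu_\tau''\theta\,dt=O(bL^{-7/4})$. So in \eqref{law} we may replace $\mu_\tau\cK f''$ by $-\mu_\tau''f\log t$.

With $\Lambda=\log(\kappa t/\mu)-1$ we have the identity
$$\Big(\mu\log\frac\mu\kappa\Big)''-\mu''\log t-\frac{\mu'^2}{2\mu}=-(\Lambda\mu')'+\frac\mu{2t^2}-\frac{(\mu'-\mu/t)^2}{2\mu}.$$
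For $\mu_\tau$, the last term is $O(bL^{-3/2})$ in $L^1(I)$ by \eqref{mono}. Regard $b$ as a function of $x$ and put $g=b\log(\kappa/b)$, so that $\Lambda\mu'=g-b-g_x$. Let a bar denote convolution in $x$ with a fixed mollifier. We have proved that
\begin{equation}\label{ode}
\pa_x(\bar g-\bar g_x-\bar b)=-\tfrac12\bar b+O(bL^{-3/2}).
\end{equation}

\step5{The case $\ell=1$: integration} Let $JF(x)=\int_0^\infty e^{-y}F(x+y)dy$. This operator inverts $1-\pa_x$, and $J=1+\pa_xJ$. Applying it to \eqref{ode},
$$\pa_x\big(\bar g-\tfrac12J\bar b\big)=-\tfrac12\bar b+O(bL^{-3/2}).$$
By \eqref{mono}, both $\bar b$ and $J\bar b$ equal $b(1+O(L^{-3/4}))$, and $\bar g=\bar b\log(\kappa/\bar b)+O(bL^{-3/4})$. Define a small $b_1>0$ by
$$\bar g-\tfrac12J\bar b=b_1\Big(\log\frac\kappa{b_1}-\frac12\Big).$$
Then $b_1=\bar b(1+O(L^{-7/4}))$. The function $M=\log(\kappa/b_1)-\frac32$ satisfies
$$MM_x=\tfrac12+O(M^{-3/2}).$$
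Hence $M^2=x+O(x^{1/4})$, and $M=\sqrt x+o(1)$. We conclude that
$$b\sim\kappa e^{-3/2}e^{-\sqrt x}=2e^{-5/3}e^{-\sqrt x}.$$
Since $\lambda\sim\mu/\sqrt8$, this is \eqref{r1}. Theorem \ref{th1} is proved.\qed

\section{Construction of the blow up solutions}

In this section $\mu$ is a given function, and the solution will satisfy $u(t,0)=1/\mu(t)$.

\subsection{The inner solution}

We work on unions of triangles $\{(t',r'):0\le r'\le r-|t-t'|\}$.

\begin{lemma}\label{side}
Let $f$ be continuous for $r>0$, with $rf$ locally bounded. There is a unique solution $v=\cS f$ of $(\Delta-\pa_t^2)v=f$ in $r>0$ with $v=O(r)$. It satisfies
\begin{equation}\label{S}
|\cS f(t,r)|\le\frac12\int_0^rr'\sup_{|t'-t|\le r-r'}|f(t',r')|\,dr' .
\end{equation}
\end{lemma}

\begin{proof}
By d'Alembert's formula in the $r$ direction, the problem for $\varphi=r^{3/2}v$ is
$$\varphi=\frac12\iint\Big(\frac34r'^{-2}\varphi+r'^{3/2}f\Big)dt'dr',$$
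where the integral is over the triangle. This is a contraction with constant $\frac15$ for the norm $\sup r^{-5/2}|\varphi|$.

The kernel is positive. So $|v|$ is bounded by the solution whose source is any time independent majorant $\bar f$ of $|f|$. That solution is $\frac12\int_0^rr'(1-r'^2/r^2)\bar f\,dr'$.
\end{proof}

The operator $\cS$ commutes with $\pa_t$. Given smooth functions $\nu(t)$ and $g(t)$, let
$$F[\nu,g]=\frac\nu{r^2}+w_0+\cS\pa_t^2w_0,\qquad w_0=\frac12\nu''\log r+g .$$
This is the only free wave in $r>0$ which equals $\nu r^{-2}+w_0+O(r)$. We also set
$$g_\mu=-\mu''\Big(\frac12\log\mu+\frac56\Big)-\frac{\mu'^2}{4\mu}.$$

\begin{lemma}\label{um}
Let $b\ll1$. Assume that on an interval of bounded length, $\mu\approx b$ and $\mu^{(j)}=O(b^{1-})$ for all $j$. Then on the triangle with this base there is a unique smooth solution $u_\mu=W+w$ of $\Box u=8u^3$ with $w(t,0)=0$. It satisfies
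$$|\pa_t^jw|+|r\pa_rw|=O(b^{1-}).$$
For $r\approx1$, the difference $R_\mu=u_\mu-F[\mu,g_\mu]$ and all its derivatives are $O(b^{2-})$. If $\mu$ depends on a parameter with the same bounds, these estimates also hold for derivatives in the parameter.
\end{lemma}

\begin{proof}
The equation is $w=\cS(\pa_t^2W-24W^2w-24Ww^2-8w^3)$. For bounded $r$,
$$\int r\sup_t(W^2+W)dr\les1,\qquad\int r\sup_t|\pa_t^jW|dr=O(b^{1-}).$$
By \eqref{S} and Gronwall's lemma, the Picard iterates are $O(b^{1-})$ and converge. Since $\pa_t^jW=O(b^{0-})W$, induction on $j$ bounds their time and parameter derivatives in the same way. The equation then gives the $r$ derivatives and the smoothness on the axis.

Let $T_1$ and $T_2$ solve $HT_1=-Y$ and $HT_2=-Z$ with $T_i(0)=0$. The Wronskians $y^3(T_i'Y-T_iY')$ equal the integrals of $Y^2$ and $YZ$ over the ball of radius $y$. So \eqref{int} gives
$$T_1=\tfrac12\log y-\tfrac56+O(1/y),\qquad T_2=-\tfrac14+O(1/y).$$
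These remainder bounds hold for all $y>0$ and are stable under $y\pa_y$.

Let $w_0$ correspond to $F[\mu,g_\mu]$, and put
$$w_1=\mu''T_1(r/\mu)+\frac{\mu'^2}\mu T_2(r/\mu),\qquad w_2=\cS\pa_t^2w_0 .$$
Then $-Hw_1=\pa_t^2W$, $w_1-w_0=O(b^{2-}/r)$ and $w_2=O(b^{1-}r)$, with all time derivatives. The difference $v=w-w_1-w_2$ vanishes on the axis and solves
$$(\Delta-\pa_t^2+24W^2)v=\pa_t^2(w_1-w_0)-24W^2w_2-24Ww^2-8w^3 .$$
By \eqref{S} and Gronwall's lemma, $v$ and its time derivatives are $O(b^{2-})$. Since $R_\mu=(W-\mu r^{-2})+(w_1-w_0)+v$, the lemma follows.
\end{proof}

\subsection{The outer solution}

Let $S^a$ be the class of smooth functions with $\pa^jf=O(t^{a-j-})$ for all $j$. We use it for functions of small $t>0$, and for radial functions on the cone $r\le t$, boundary included. We write $\mathcal C^\infty$ for functions of $t$ which are smooth up to $t=0$. Functions are cut off away from $t=0$ before $\cK^*$ is applied. Modulo $\mathcal C^\infty$, the result does not depend on the cut off.

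\begin{lemma}\label{ext}
Let $a\ge2$.

\noindent{\rm (i)} If $f\in S^{a-4}$, there is $V\in S^{a-2}$ with $\Box V=f$.

\noindent{\rm (ii)} If $\nu\in S^a$ and $g\in S^{a-2}$, there is $V\in S^{a-2}$ with
$$\Box V=-[\Box,\chi(2r/t)]F[\nu,g],\qquad V(t,0)=\tfrac12\cK^*\nu''-\tfrac12\big(\log2+\tfrac12\big)\nu''-g\mod\mathcal C^\infty .$$
\end{lemma}

\begin{proof}
(i) Extend $f$, with the same bounds, to a function supported in $r\le2t$. Split it into dyadic pieces $t\approx\sigma$. For each piece, solve the wave equation with zero data at times $t\gg\sigma$. The solution satisfies $\pa^jV_\sigma=O(\sigma^{a-2-j-})$ for $0\le t\les\sigma$, and it is a free wave near the origin.

Subtract from $V_\sigma$ its Taylor terms of degree $<a-2$ at the origin. These terms form a free wave. Taylor's formula controls the sum over $\sigma\gg t$. For $\sigma\ll t$ only the subtracted polynomials remain, and their sum is geometric. So the series converges in $S^{a-2}$.

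(ii) Apply the same procedure to the time reversed waves \eqref{psi} generated by the dyadic pieces of $\nu$. This gives a free wave $\Gamma$ on $0<r\le t$, of class $S^{a-2}$ in $r\ge t/8$. By \eqref{exp}, $\Gamma=F[\nu,g_1]$ for $r<t$. Here $g_1\in S^{a-2}$ differs from $\frac12\cK^*\nu''-\frac12(\log2+\frac12)\nu''$ by a polynomial.

Take $V=\Gamma-\chi(2r/t)F[\nu,g]$. In $r\le t/4$ this is the wave \eqref{mean} with trace $g_1-g$.
\end{proof}

For $(\nu,g)=(\mu,g_\mu)$, the trace in (ii) is $\frac12\cE(\mu)$, where
$$\cE(\mu)=\mu''\Big(\log\frac\mu\kappa+1\Big)+\frac{\mu'^2}{2\mu}+\cK^*\mu'' .$$
This is the operator which appears in weak form in \eqref{law}. The next lemma is proved in Appendix B.

\begin{lemma}\label{scal}
Let $\ell\ge2$ and $\delta=\frac1{10}$.

\noindent{\rm (i)} There is $\mu_0\in S^\ell$ such that $\mu_0\sim c\,t^\ell|\log t|^{-\ell/(\ell-1)}$ for some $c>0$, and $\cE(\mu_0)\in S^{\ell-2+\delta}+\mathcal C^\infty$.

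\noindent{\rm (ii)} Let $\ell<a_1<a$ with $a_1\notin\mathbb Z$, and let $f\in S^{a-2}$. There is $\nu\in S^{a_1}$ such that $\cE'(\mu_0)\nu-f\in S^{a_1-2+\delta}+\mathcal C^\infty$.
\end{lemma}

\subsection{Proof of Theorem \ref{th2}}

Let $\varrho(t)=t/2$ in case (a). In case (b), let $\mu=\sqrt8\lambda_0$ and $\varrho=\mu^{1/10}$. Put $\xi_1=\chi(r/\varrho)$ and $\xi_2=\chi(2r/\varrho)$. We look for $u=\xi_1u_\mu+V$ on the cone, and define
$$\cR(\mu,V)=\Box V+[\Box,\xi_1]u_\mu-8(1-\xi_2)\big((\xi_1u_\mu+V)^3-\xi_1u_\mu^3\big).$$
Suppose that $\cR(\mu,V)=0$ and $V(t,0)=0$. Then \eqref{S} and Gronwall's lemma give $V=0$ in $r\le\varrho/2$, and it follows that $\Box u=8u^3$. We first satisfy these two conditions up to flat errors. Here flat means that every time derivative is $O(t^k)$ for all $k$.

\step1{Matching in case {\rm (a)}} Let $\mu-\mu_0\in S^{\ell+3\delta/4}$. We rescale at each $\tau$ and apply Lemma \ref{um} with $b=\mu(\tau)/\tau$. This defines $u_\mu$ in $r\le t/2$. If $\nu\in S^a$ with $a>\ell$, then in $t/8\le r\le t/2$,
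\begin{equation}\label{diff}
u_\mu\in S^{\ell-2},\qquad R_\mu\in S^{\ell-1},\qquad u_{\mu+\nu}-u_\mu\in S^{a-2},\qquad R_{\mu+\nu}-R_\mu\in S^{a-1}.
\end{equation}
For the differences, apply Lemma \ref{um} to the family $\mu+\theta\tau^{\ell-a+\epsilon}\nu$, $|\theta|\le1$, with $\epsilon>0$ arbitrarily small. Then integrate in $\theta$ from $0$ to $\tau^{a-\ell-\epsilon}$.

Say that $(\mu,V)$ has order $a$ if
$$\mu-\mu_0\in S^{\ell+3\delta/4},\qquad V\in S^{\ell-2},\qquad\cR(\mu,V)\in S^{a-4},\qquad V(\cdot,0)\in S^{a-2}.$$
We shall use the following observation. A trace in $S^\alpha\cap(S^{\alpha'}+\mathcal C^\infty)$, with $\alpha'>\alpha$, can be brought into $S^{\alpha'}$ by subtracting a polynomial free wave of class $S^\alpha$. Thus Lemma \ref{ext}(ii) for $(\mu_0,g_{\mu_0})$, Lemma \ref{scal}(i) and \eqref{diff} produce a pair of order $\ell+\delta$.

Suppose that $(\mu,V)$ has order $a\ge\ell+\delta$, and choose a non integer $a_1\in(a-\delta/4,a)$. Lemma \ref{ext}(i) gives $V_1\in S^{a-2}$ with $\Box V_1=-\cR(\mu,V)$. Let $\nu$ be given by Lemma \ref{scal}(ii) with $f=-2(V+V_1)(\cdot,0)$. Let $V_2\in S^{a_1-2}$ be given by Lemma \ref{ext}(ii) for $(\nu,g_{\mu+\nu}-g_\mu)$. Modulo $\mathcal C^\infty$, its trace is
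$$\tfrac12\big(\cE(\mu+\nu)-\cE(\mu)\big)\in\tfrac12\cE'(\mu_0)\nu+S^{a_1-2+3\delta/4}.$$
After subtracting a polynomial free wave from $V_2$, the trace of $V+V_1+V_2$ therefore lies in $S^{a-2+\delta/2}$.

The new residual is $[\Box,\xi_1](R_{\mu+\nu}-R_\mu)$ plus a difference of cubic terms. By \eqref{diff} it lies in $S^{a_1-3}$. So $(\mu+\nu,V+V_1+V_2)$ has order $a+\delta/2$.

We iterate, and sum the corrections with cut offs to rapidly shrinking neighbourhoods of $t=0$, as in Borel's lemma. By \eqref{diff}, the resulting pair has every order. Subtracting the flat function $V(t,0)$ from $V$, we obtain $V(t,0)=0$ with $\cR(\mu,V)$ flat.

\step2{Matching in case {\rm (b)}} Extend $\mu$ by $0$ for $t<0$. Since $\mu$ is nondecreasing, the Landau--Kolmogorov inequality on $(-\infty,t]$ gives $\mu^{(j)}(t)=O(\mu(t)^{1-})$ for all $j$. In particular $\varrho'\to0$, and $\mu\approx\mu(t)$ on $[t-\varrho(t),t+\varrho(t)]$.

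Lemma \ref{um} thus defines $u_\mu$ in $r\le\varrho$. We take $V=0$. The residual $\cR(\mu,0)$ is supported in $\varrho/4\le r\le\varrho$, and its time derivatives are $O(\mu^{1-}\varrho^{-4})$. So it is flat.

\step3{Exact solution in the cone} In both cases, let $\tilde u=\xi_1u_\mu+V$. On the support of $1-\xi_2$ we have $|\tilde u|\les t^{-1/2}$, and each time derivative of $\tilde u$ is bounded by a power of $1/t$. We solve
$$v=\cS\Big(\cR(\mu,V)-8(1-\xi_2)\big((\tilde u+v)^3-\tilde u^3\big)\Big)\qquad\mbox{on }r<t,\quad t+r\le t_1 .$$
On each triangle, $t+r$ is maximal at the apex. By \eqref{S}, this map is therefore a contraction on $\{|v|\le1\}$ for each norm $\sup(t+r)^{-k}|v|$, with a constant $O(t_1)$ independent of $k$. Differentiating the iterates in $t$ and arguing by induction, we find that $v$ is flat.

The equation, viewed as an ODE in $r$, shows that $\pa_rv$ is flat. It also shows that all derivatives of $v$ are locally bounded up to $r=t>0$. We have $\cR(\mu,V+v)=0$ and $(V+v)(t,0)=0$. So $u=\tilde u+v$ solves $\Box u=8u^3$, and it is smooth on $r\le t$, $0<t\le t_1/2$, boundary included.

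\step4{Extension to $\RR^4$} Let $\xi=\chi(2r/t)$. In $r\ge t/4$ we have $|u|+t|\pa u|\les t^{-1/2}$. The function
$$f=-[\Box,\xi]u+8\big((1-\xi)-(1-\xi)^3\big)u^3$$
is smooth and supported in $t/4\le r\le t/2$, and $\|f(t)\|_{L^2}\les t^{-1/2}$.

Choose $t_2$ small. Extend the Cauchy data of $(1-\xi)u$ at time $t_2$ to radial $\mathcal C_c^\infty$ data of energy norm $O(t_2^{1/2})$. By the Strichartz estimate in $L^3_tL^6_x$, the equation $\Box z=8z^3+f$ with these data has a solution with $(z,z_t)\in\mathcal C([0,t_2],\dot H^1\times L^2)$, of size $O(t_2^{1/2})$. It is smooth for $t>0$. By finite speed of propagation it equals $(1-\xi)u$ in the cone. So $\xi u+z$ is a smooth solution on $(0,t_2]\times\RR^4$.

Lemma \ref{um} and the bounds on $V$ and $v$ show that $(\xi u-W,\pa_t(\xi u))\to0$ in $\dot H^1\times L^2$ as $t\to0$. In the original variables this is \eqref{one}, with $\lambda=\mu/\sqrt8$ and a limit $(u^*,v^*)$ of size $O(t_2^{1/2})$. The energy bound follows for $t_2$ small. In case (a), the scaling symmetry multiplies $c$ by $\sigma^{\ell-1}$, so every $c>0$ is attained. Theorem \ref{th2} is proved.\qed

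\appendix

\section{An observability estimate}

\begin{lemma}\label{obs}
There are $\delta_0>0$ and $C$ with the following property. Let $R$ be large, $R_0=R^{\delta_0}$ and $\omega\in\RR$. Let $G\in H^1(y<R)$ be radial, with $(G,\Phi)=0$ and
$$(H-\omega^2)G\in\omega f_1+f_2+\mathbb CY .$$
Then, with $\|f\|=\|f_1\|_{L^2(y<R)}+\|f_2\|_{H^{-1}(y<R)}$,
$$\|G\|_{L^2(y\le R_0)}\les R_0^{-1}\|G\|_R+R^C\|f\| .$$
\end{lemma}

\begin{proof}
We choose $1\gg\delta_1\gg\delta_2\gg\delta_3\gg\delta_0$, and write $\langle\omega\rangle=1+|\omega|$.

\step1{High frequencies} Let $|\omega|\ge R^{\delta_3}$. Test the equation against $\theta=\chi_{2R_0}^2\bar G-(\chi^2_{2R_0}\bar G,Y)\Phi$. We have $(\theta,Y)=0$ and $(G,\theta)=\|\chi_{2R_0}G\|^2_{L^2}$. Hence
$$\omega^2\|\chi_{2R_0}G\|_{L^2}^2\les R_0^C\|G\|_R\big(\|G\|_R+|\omega|\|f\|\big),$$
which is sufficient.

\step2{Polynomial bounds} If $(H-\omega^2)\varphi=k$, then $\mathsf e=|\varphi'|^2+(\omega^2+y^{-2})|\varphi|^2$ satisfies
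$$|\mathsf e'|\les\mathsf e/y+\mathsf e^{1/2}|k|$$
uniformly in $\omega$. On $y\le c/\langle\omega\rangle$, regular solutions are given by Volterra iteration. Two consequences follow for $y\ge1$.

First, if $|k|\le1/y$, the solution vanishing at the origin has $H^1$ norm $O((\langle\omega\rangle y)^C)$ on the ball of radius $y$. Second, the homogeneous solution $\varphi_\omega$ with $\varphi_\omega(0)=1$ satisfies $\mathsf e\gtrsim(\langle\omega\rangle y)^{-C}$.

Let $(H-\omega^2)T_\omega=-Y$ with $T_\omega(0)=0$. Since $Y(0)=-1$, we have $HT_\omega=\omega^2T_\omega-Y=\varphi_\omega$.

\step3{A lower bound} We claim that for $|\omega|\le R^{\delta_1}$ there is a nonzero $\theta\in H^1_0(y<R)$ with
\begin{equation}\label{low}
|(\varphi_\omega,\theta)|\gtrsim R^{\delta_2}\|\nabla\theta\|_{L^2}.
\end{equation}
Let $\xi\ge0$ be a bump function in $(\frac12,1)$. If $|\omega|\le R^{-\delta_1}$, take $\theta=\xi(y/R^{\delta_2})$. Then $(Y,\theta)\approx R^{2\delta_2}$ and $\|\nabla\theta\|_{L^2}\approx R^{\delta_2}$, while $\omega^2T_\omega$ is negligible.

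Otherwise, $z=y^{3/2}\varphi_\omega$ solves $z''+\omega^2z=O(y^{-2})z$. By Gronwall's lemma, $z'^2+\omega^2z^2$ is comparable to a constant $\mathsf e_\infty$ on $y\ge1+1/|\omega|$. By step 2, $\mathsf e_\infty\gtrsim R^{-C\delta_1}$. An integration by parts gives
$$\int\xi(y/R)(z'^2-\omega^2z^2)dy=O(\mathsf e_\infty/|\omega|).$$
For $\theta=\xi(y/R)\varphi_\omega$ we get $\omega^2(\varphi_\omega,\theta)\approx R\mathsf e_\infty$ and $\|\nabla\theta\|_{L^2}^2\les R\mathsf e_\infty$. The ratio in \eqref{low} is then $\gtrsim R^{1/2-C\delta_1}$, which proves the claim.

\step4{Conclusion} Let $|\omega|\le R^{\delta_3}$. Solve $(1-\Delta)G_1=\omega f_1+f_2$ in $H_0^1(y<R)$, so that $|G_1|\les\langle\omega\rangle\|f\|/y$. Then solve $(H-\omega^2)G_2=(1+24W^2+\omega^2)G_1$ from the origin. By step 2, $\|G_1+G_2\|_{H^1}\les R^C\|f\|$.

The remainder $G_0=G-G_1-G_2$ belongs to $H^1$ and satisfies $(H-\omega^2)G_0\in\mathbb CY$. So $G_0=c_1Y+c_2T_\omega$, and $HG_0=c_2\varphi_\omega$. By \eqref{low}, $|c_2|\les R^{-\delta_2}\|G_0\|_R$. The orthogonality condition gives $|c_1|\les R^{C\delta_3}|c_2|+R^C\|f\|$. Since $\|T_\omega\|_{L^2(y\le R_0)}\les R^{C\delta_3}$, the lemma follows.
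\end{proof}

\section{Solution of the nonlocal equation}

This appendix contains the proof of Lemma \ref{scal}. We write $x=|\log t|$.

\step1{Truncation of the kernel} For every $d>0$,
$$\cK^*f(t)=-f(t)\log d-\int_d^\infty f(t+s)\frac{ds}s-\int_0^d\big(f(t+s)-f(t)\big)\frac{ds}s .$$
Take $d=t^{1+\delta}$. If $f\in S^\alpha$, the last term lies in $S^{\alpha+\delta}$. If $t^{-n-1}f$ is integrable at $0$, the first integral differs by a polynomial from
$$\mathcal T_nf(t)=\int_0^\infty\Big(\frac{\mathbf 1_{\sigma>1+t^\delta}}{\sigma-1}-\sum_{j=0}^n\sigma^{-j-1}\Big)f(t\sigma)\,d\sigma .$$
It therefore suffices to solve, for small $t$, the equation
\begin{equation}\label{trunc}
\Lambda\mu''=-\mathcal T_n\mu''+\frac{\mu'^2}{2\mu},\qquad\Lambda=\log\frac{\kappa t^{1+\delta}}\mu-1,
\end{equation}
and its linearization with a source. In both problems the unknown is the second derivative, which we integrate twice from $t=0$.

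\step2{Proof of {\rm (i)}} Let $n=\ell-2$, $\mu''=t^n\varphi(x)$ and $p=\frac\ell{\ell-1}$, with $\varphi$ supported in $x\ge1$. Then
$$t^{-n}\mathcal T_n\mu''=-\int_x^\infty\varphi+\mathcal A\varphi,\qquad \mathcal A\varphi(x)=\int_0^\infty k(t,\sigma)\varphi(x-\log\sigma)d\sigma .$$
The kernel $k$ is bounded for $\sigma\le1+t^\delta$, and equals $\frac1{\sigma(\sigma-1)}$ beyond. Equation \eqref{trunc} becomes
$$\varphi=\mathcal M(\varphi):=\Lambda^{-1}\Big[\int_x^\infty\varphi-\mathcal A\varphi+\frac{\mu'^2}{2t^n\mu}\Big].$$

Let $\varphi_0$ be smooth and equal to $x^{-p}$ for $x\ge2$, and let $p_1=p+\frac12$. We look for $\varphi=\varphi_0+\varphi_1$, where $|\varphi_1|\le x^{-p_1}$ and $\varphi_1$ is supported in $x\ge x_0\gg1$. For such $\varphi$,
$$\mu\sim\frac{t^\ell x^{-p}}{\ell(\ell-1)},\qquad\Lambda=(\ell-1-\delta)x+O(\log x).$$
Since $\int_x^\infty\varphi_0=(\ell-1)x\varphi_0$ and $\mathcal A\varphi_0=(\delta x+O(1))\varphi_0$, we have $\mathcal M(\varphi_0)-\varphi_0=O(x^{-p-1}\log x)$.

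In the norm $\sup x^{p_1}|\cdot|$, the variations of $\Lambda^{-1}$ and of the last term contribute $O(1/x_0)$ to the Lipschitz constant of $\mathcal M$. This constant is thus at most
$$\frac{(p_1-1)^{-1}+\delta}{\ell-1-\delta}+o(1)\le\frac{\frac23(\ell-1)+\delta}{\ell-1-\delta}+o(1)<\frac9{10}.$$
Let $\vartheta$ increase smoothly from $0$ to $1$ on $[x_0,x_0+1]$. The map $\varphi_1\mapsto\vartheta\,(\mathcal M(\varphi_0+\varphi_1)-\varphi_0)$ is then a contraction of the unit ball. Its fixed point solves \eqref{trunc} for small $t$.

To obtain the symbol bounds, apply $\pa_x^j$ to this map. The terms containing $\pa_x^j\varphi_1$ obey the same bound $\frac9{10}$. The other terms, including those produced by the moving endpoint $1+t^\delta$, contain fewer derivatives and are $O(x^{-p_1})$ by induction. So the iterates satisfy $|\pa_x^j\varphi_1|\le C_jx^{-p_1}$ for all $j$. This proves (i).

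\step3{Proof of {\rm (ii)}} Let $n$ be the integer part of $a_1-2$. The linearized equation has the form
$$\Lambda\nu''=-\mathcal T_n\nu''+\frac{k_1\nu'}t+\frac{k_2\nu}{t^2}-f,$$
where $k_1$ and $k_2$ are bounded with all their $x$ derivatives. Since $n<a_1-2<n+1$, the absolute value of the kernel of $\mathcal T_n$ has integral $\delta x+O(1)$ against $\sigma^{a_1-2}$.

After division by $\Lambda$ and multiplication by a cut off $\vartheta$ as above, we obtain a contraction for the norm $\sup t^{2-a_1}|\nu''|$. Its constant is $\frac\delta{\ell-1-\delta}+o(1)$. Derivatives are bounded as in step 2, so $\nu\in S^{a_1}$.\qed

\begin{thebibliography}{99}

\bibitem{Caf} Caffarelli, L.A., The obstacle problem revisited, J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem{CKLS} C\^ote, R.; Kenig, C.E.; Lawrie, A.; Schlag, W., Profiles for the radial focusing 4d energy-critical wave equation, arXiv:1402.2307.

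\bibitem{DPW} D\'avila, J.; del Pino, M.; Wei, J., Singularity formation for the two-dimensional harmonic map flow into $S^2$, Invent. Math. 219 (2020), 345--466.

\bibitem{DKMM} Duyckaerts, T.; Kenig, C.E.; Martel, Y.; Merle, F., Soliton resolution for critical co-rotational wave maps and radial cubic wave equation, Comm. Math. Phys. 391 (2022), 779--871.

\bibitem{DM} Duyckaerts, T.; Merle, F., Dynamics of threshold solutions for energy-critical wave equation, Int. Math. Res. Pap. (2008).

\bibitem{El} Elaydi, S., An introduction to difference equations, third edition, Springer, 2005.

\bibitem{HR} Hillairet, M.; Rapha\"el, P., Smooth type II blow-up solutions to the four-dimensional energy-critical wave equation, Anal. PDE 5 (2012), 777--829.

\bibitem{Jb} Jendrej, J., Bounds on the speed of type II blow-up for the energy critical wave equation in the radial case, arXiv:1509.03331.

\bibitem{J5} Jendrej, J., Construction of type II blow-up solutions for the energy-critical wave equation in dimension 5, arXiv:1503.05024.

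\bibitem{JLR} Jendrej, J.; Lawrie, A.; Rodriguez, C., Dynamics of bubbling wave maps with prescribed radiation, arXiv:1908.08512.

\bibitem{JXYZ} Jendrej, J.; Xu, J.; Yuan, X.; Zhao, L., Quantized slow blowup dynamics for the energy-critical Schr\"odinger map flow, arXiv:2610.20313.

\bibitem{Je} Jeong, U., Quantized slow blow-up dynamics for the energy-critical corotational wave maps problem, arXiv:2312.16452.

\bibitem{JKKK} Jeong, U.; Kim, K.; Kim, T.; Kwon, S., Classification of single-bubble blow-up solutions for the Calogero--Moser derivative nonlinear Schr\"odinger equation, preprint (2026).

\bibitem{Ka} Kadar, I., Smooth finite time singularity formation without quantization, arXiv:2603.14985.

\bibitem{KM} Kenig, C.E.; Merle, F., Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation, Acta Math. 201 (2008), 147--212.

\bibitem{KK} Kim, K., Sharp universal rate for stable blow-up of corotational wave maps, arXiv:2202.11150.

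\bibitem{TK} Kim, T., Smooth radial quantized type II blow-up for the three-dimensional energy-critical nonlinear Schr\"odinger equation, arXiv:2610.26127.

\bibitem{KST} Krieger, J.; Schlag, W.; Tataru, D., Slow blow-up solutions for the $H^1(\RR^3)$ critical focusing semilinear wave equation, Duke Math. J. 147 (2009), 1--53.

\bibitem{RR} Rapha\"el, P.; Rodnianski, I., Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems, Publ. Math. Inst. Hautes \'Etudes Sci. 115 (2012), 1--122.

\bibitem{Sa} Samuelian, D., Construction of blow-up solutions for the focusing energy-critical nonlinear wave equation in $\RR^4$ and $\RR^5$, arXiv:2407.08444.

\end{thebibliography}
\end{document}
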